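\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,esint,geometry,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\uu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\zz}{\mathbf z}
\newcommand{\one}{\mathbf 1}
\newcommand{\D}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{De Giorgi's problem for a system with a sphere of minima}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study entire minimizers $\uu:\R^n\to\R^m$ of
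$$
\int\Big(\frac12|\D\uu|^2+F(|\uu|)\Big),
$$
where the potential vanishes at the origin and on the unit sphere, as
$|\uu|^2(1-|\uu|^2)^2$ does.

First, we prove an improvement of flatness for the direction $\uu/|\uu|$
across the diffuse interface. For $m\ge3$ we then decide, for all but four
pairs $(n,m)$, whether every entire minimizer is one-dimensional. The answer
is yes if $n\le\min\{m-1,5\}$, or if $n=6$ and $m\ge11$, and no if
$n\ge\min\{m,7\}$. For $m=3$, the minimizers with an interface are all
one-dimensional exactly when $n\le3$. Finally, for $m=2$ and $n\le7$,
minimizers without vortices are one-dimensional.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Background}

\subsection{Energy minimizers}

Let $F$ be a smooth even function on $\R$ such that
\begin{equation}\label{F}
F(0)=F(1)=0,\quad F''(0),F''(1)>0,\quad F>0\ \text{in }(0,1),\quad
F'>0\ \text{in }(1,\infty).
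\end{equation}
The scalar theory of phase transitions deals with functions
$\rho:\Omega\to[0,1]$, $\Omega\subset\R^n$, $n\ge2$, that minimize
$$
J_0(\rho,\Omega)=\int_\Omega\Big(\frac12|\D\rho|^2+F(\rho)\Big).
$$
De Giorgi's problem for minimizers asks whether every minimizer in $\R^n$
depends on one variable only. Savin \cite{Sav09} proved this for $n\le7$. For
the quartic potential there are counterexamples when $n\ge8$ \cite{LWW17}.
Recent progress on stable and monotone scalar solutions is in
\cite{CFFFS26,LLWWWW26,OAI26}.

Here we take up the same problem for maps $\uu:\Omega\to\R^m$, $m\ge2$, and
the energy
\begin{equation}\label{J}
J(\uu,\Omega)=\int_\Omega\Big(\frac12|\D\uu|^2+F(|\uu|)\Big).
\end{equation}
By a \emph{minimizer} in $\Omega$ we mean a map $\uu\in H^1_{\loc}$ with
$|\uu|\le1$ whose energy cannot be lowered by a compactly supported
perturbation. Minimizers are $C^2$ solutions of
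\begin{equation}\label{sys}
\Delta\uu=\frac{F'(|\uu|)}{|\uu|}\,\uu .
\end{equation}
For bounded entire solutions, $|\uu|\le1$ is automatic by the maximum
principle.

The energy \eqref{J} describes a disordered phase $\uu=0$ coexisting with an
ordered phase $|\uu|=1$. With $m=2$ and $F(t)=t^2(1-t^2)^2$ it is the
Chern--Simons--Higgs energy without magnetic field \cite{KS08}. Phase
transitions between wells of positive dimension go back to Rubinstein,
Sternberg and Keller \cite{RSK89}. Their sharp interface limit couples a
minimal surface, or a mean curvature flow, with harmonic maps; see
\cite{LPW12,LW23,LL21}. Park, Wang, Zhang and Zhang \cite{PWZZ17} raised
questions of De Giorgi type for such a transition, the isotropic--nematic
interface.

The known rigidity results for systems concern other situations. The wells
are isolated points in \cite{AF15,Gen26}. In \cite{DHP24} the energy density
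decays exponentially away from a vortex set, and in \cite{MP10} there is no
interface. For \eqref{J}, the direction of $\uu$ can vary at no potential
cost, and the ordered phase can contain defects, so that even the density
estimates of \cite{CC95} fail. To our knowledge, entire minimizers of
\eqref{J} with an interface had not been classified in any dimension
$n\ge2$. This is the question we address.

\subsection{Notation}

Points of $\R^n$ are written $x=(x',x_n)$, and $B_r(x)$ is the open ball,
with $B_r=B_r(0)$. We let $\Sp$ be the unit sphere of $\R^m$. The letters $e$
and $f$ denote unit vectors of $\R^n$ and $\R^m$, and $f^1,\dots,f^m$ is the
canonical basis of $\R^m$. A \emph{half-space} $P$ is a set
$\{\langle x,e\rangle>b\}$ with $b\in[-\infty,\infty]$, so that $\emptyset$
and $\R^n$ are included. We set
$$
j(\rho)=\frac12|\D\rho|^2+F(\rho),\qquad \Phi(t)=\int_0^t\sqrt{2F},\qquad
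\sigma=\Phi(1).
$$
Then $|\D\Phi(\rho)|\le j(\rho)$. On $[0,1]$, the function $\sqrt F$ is
Lipschitz and
\begin{equation}\label{quad}
ct^2(1-t)^2\le F(t)\le Ct^2,\qquad ct^2\le\Phi(t)\le Ct^2 .
\end{equation}
Let $u_0:\R\to(0,1)$ solve $u_0'=\sqrt{2F(u_0)}$, $u_0(0)=1/2$. We call the
minimizers
$$
\uu(x)=u_0(\langle x,e\rangle-b)\,f,\qquad b\in\R,
$$
\emph{planar}. A constant is universal if it depends only on $n$, $m$ and
$F$.

\subsection{Main results}

Our first theorem answers De Giorgi's question for $m\ge3$.

\begin{thm}\label{thm:main}
Let $m\ge3$.
\begin{enumerate}
\item[(a)] If $n\le\min\{m-1,5\}$, or if $n=6$ and $m\ge11$, then every
minimizer in $\R^n$ is constant or planar.
\item[(b)] If $n\ge\min\{m,7\}$, there is a minimizer in $\R^n$ that is
neither constant nor planar.
\end{enumerate}
\end{thm}

In particular, dimension seven is never admissible, in contrast with the
scalar case. We do not decide the four cases $n=6$, $7\le m\le10$. Our proof
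gives (a) there too if every $0$-homogeneous minimizing harmonic map
$\R^6\to\Sp$ is constant.

The examples in (b) are point defects in the ordered phase. It is thus
natural to consider separately the minimizers that \emph{have an interface},
by which we mean that
$$
\uu\not\equiv0\qquad\text{and}\qquad\liminf_{R\to\infty}\fint_{B_R}|\uu|<1 .
$$

\begin{thm}\label{thm:int}
\begin{enumerate}
\item[(a)] If $n=m=3$, every entire minimizer with an interface is planar.
\item[(b)] If $m\ge3$ and $n\ge m+1$, there is an entire minimizer with an
interface that is not planar.
\end{enumerate}
\end{thm}

Hence, for $m=3$, De Giorgi's statement for interfaces holds if and only if
$n\le3$. For $m=2$ we show that vortices are the only possible obstruction.

\begin{thm}\label{thm:two}
Let $m=2$ and $n\le7$. An entire minimizer without zeros is constant or
planar.
\end{thm}

We do not classify the minimizers with zeros when $m=2$, and the Landau--de
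Gennes potential of \cite{PWZZ17} is not of the form \eqref{J}.

In arbitrary dimension we have a counterpart of Savin's flatness theorem.
Flatness must now involve the target direction as well.

\begin{defn}[Flatness]
A map $\uu$ is \emph{$\bar\eps$-flat} in $B_R$ if there are unit vectors $e$
and $f$ with
$$
\fint_{B_R}\big|\uu-\one_{\{\langle x,e\rangle>0\}}f\big|\le\bar\eps .
$$
\end{defn}

\begin{thm}\label{thm:flat}
Let $m\ge3$, $n\ge2$. There is a universal $\bar\eps>0$ such that an entire
minimizer which is $\bar\eps$-flat in $B_{R_k}$, for a sequence
$R_k\to\infty$, is planar.
\end{thm}

Our method comes from the work of De Silva, Jeon and Shahgholian \cite{DJS25}
on the free boundary system $\Delta\uu=|\uu|^{p-2}\uu$, which builds on
\cite{DT20}. Two ideas from there are used. First, although the system has no
comparison principle, $|\uu|$ is a subsolution of the scalar problem. Second,
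in the flat regime the components orthogonal to $f$, divided by the profile,
solve a linear problem, and its solution tells how to correct $f$ at the next
scale.

In our setting the first idea yields a Sobolev inequality for the measure
$|\uu|^2dx$, with no assumption on the shape of the interface or on the zeros
of $\uu$. It plays the role of the Harnack inequality of \cite{DJS25}. The
second idea then gives a decay estimate for $\uu-|\uu|f$ with no additive
error. This forces the direction to be exactly constant, at which point
Savin's theorem applies.

\subsection{The modulus and the direction}

Given a minimizer $\uu$ in $\Omega$, we write
$$
\rho=|\uu|,\qquad \omega=\uu/|\uu|\quad\text{in }\{\rho>0\}.
$$
A scalar or vector function $\psi\in H^1_{\loc}(\{\rho>0\})$ is
\emph{admissible} if, for each $D\Subset\Omega$, $\psi$ is bounded and
$\rho\D\psi$ is square integrable on $D\cap\{\rho>0\}$. Products containing
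a factor that vanishes with $\rho$ are set equal to zero on $\{\rho=0\}$.

For admissible $\psi$, the product $\rho\psi$ is the limit of
$(\rho-\delta)^+\psi$ as $\delta\to0$. It therefore lies in
$H^1_{\loc}(\Omega)$ and obeys the product rule. The map $\omega$ is
admissible, since $\rho|\D\omega|\le|\D\uu|$. If $\chi\ge0$ and $\zeta$ are
admissible and $|\zeta|=1$, then
\begin{equation}\label{polar}
J(\chi\rho\,\zeta,D)=J_0(\chi\rho,D)+\frac12\int_D\chi^2\rho^2|\D\zeta|^2 .
\end{equation}
Comparing $\uu$ with $\chi\uu$ and with $\rho\zeta$ gives the following.

\begin{prop}\label{prop:sub}
Let $\uu$ be a minimizer in $\Omega$, and let $D\Subset\Omega$.
\begin{enumerate}
\item[(i)] If $\chi$ is admissible, $0\le\chi\le1$ and $\chi=1$ outside $D$,
then $J_0(\rho,D)\le J_0(\chi\rho,D)$.
\item[(ii)] If $\zeta$ is admissible, $|\zeta|=1$ and $\zeta=\omega$ outside
$D$, then $\int_D\rho^2|\D\omega|^2\le\int_D\rho^2|\D\zeta|^2$.
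\end{enumerate}
\end{prop}

Part (i) is the variational form of the inequality $\Delta\rho\ge F'(\rho)$.

\subsection{Structure of the paper}

Section~\ref{sec:energy} gives energy estimates for $\omega$ and $\rho$.
Section~\ref{sec:sob} contains the Sobolev type inequality and the resulting
compactness. The improvement of flatness and Theorem~\ref{thm:flat} are proved
in Section~\ref{sec:flat}. The symmetry statements in low dimensions follow in
Section~\ref{sec:sym}, and the examples are constructed in
Section~\ref{sec:ex}.

\section{Energy estimates for minimizers}\label{sec:energy}

Let $\uu$ be a minimizer in $B_{r+1}$, $r\ge1$. Interior estimates for
\eqref{sys}, and comparison with a map obtained by cutting $\uu$ off in
$B_r\setminus B_{r-1}$, give
\begin{equation}\label{basic}
|\D\uu|\le C\ \text{ in }B_r,\qquad J(\uu,B_r)\le Cr^{n-1}.
\end{equation}
By the same interior estimates, minimizers in balls exhausting $\R^n$
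subconverge in $C^1_{\loc}$ to an entire minimizer.

To modify $\omega$ we use the averaged projections of Hardt, Kinderlehrer and
Lin \cite{HKL88}, which work equally well with a weight. For $y\in\R^m$,
$|y|<1/2$, let $\Pi_y(z)$ be the point where the ray from $y$ through $z$
meets $\Sp$. For $0<\delta\le1/2$ set
$$
\Pi^\delta_y(z)=\min\{1,|z-y|/\delta\}\,\Pi_y(z).
$$
Both maps fix $\Sp$ pointwise, and
\begin{equation}\label{proj}
|D\Pi_y^\delta(z)|\le\frac{C}{\max\{|z-y|,\delta\}} .
\end{equation}

\begin{lem}\label{lem:glue}
Let $m\ge3$, let $\uu$ be a minimizer in $\Omega$, and let
$B_s\Subset B_t\Subset\Omega$. For every admissible $\zeta$ with $|\zeta|=1$,
\begin{equation}\label{glue}
\int_{B_s}\rho^2|\D\omega|^2\le\int_{B_s}\rho^2|\D\zeta|^2
+C\int_{B_t\setminus B_s}\rho^2\Big(|\D\omega|^2+|\D\zeta|^2
+\frac{|\omega-\zeta|^2}{(t-s)^2}\Big).
\end{equation}
Moreover, for every $f\in\Sp$,
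\begin{equation}\label{cacc}
\int_{B_s}\rho^2|\D\omega|^2\le\frac C{(t-s)^2}\int_{B_t}\rho^2|\omega-f|^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $A=B_t\setminus B_s$. Take a cutoff $\eta$ equal to $1$ in $B_s$ and to
$0$ outside $B_t$, with $|\D\eta|\le1/(t-s)$, and put
$v=\eta\zeta+(1-\eta)\omega$. Since $m\ge3$, the integral
$\int_{|y|<1/2}|z-y|^{-2}dy$ is bounded uniformly in $z$. By Fubini's
theorem we can choose $y$ so that $\{v=y\}$ is a null set and
$$
\int_A\rho^2\frac{|\D v|^2}{|v-y|^2}\le C\int_A\rho^2|\D v|^2 .
$$
Letting $\delta\to0$ in \eqref{proj}, we see that $\Pi_y(v)$ is admissible and
that its weighted energy in $A$ is at most $C\int_A\rho^2|\D v|^2$. It equals
$\zeta$ in $B_s$ and $\omega$ outside $B_t$. Proposition~\ref{prop:sub}(ii)
gives \eqref{glue}.

Now take $\zeta=f$ and set $a(r)=\int_{B_r}\rho^2|\D\omega|^2$. For
$s\le s'<t'\le t$ we obtain
$$
a(s')\le\frac C{C+1}\,a(t')+\frac1{(t'-s')^2}\int_{B_t}\rho^2|\omega-f|^2 .
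$$
The standard iteration lemma \cite[Ch.~V, Lemma 3.1]{Gia83} yields
\eqref{cacc}.
\end{proof}

The next lemma says that $\rho$ almost minimizes $J_0$ also with respect to
perturbations that increase it. It holds for $m=2$ as well.

\begin{lem}\label{lem:almost}
Let $m\ge2$ and $\tau\in(0,1)$, and let $\uu$ be a minimizer in $B_R$, with
$R$ large depending on $\tau$. If $\tilde\rho\in H^1_{\loc}(B_R;[0,1])$ agrees
with $\rho$ outside $B_{\tau R}$, then
$$
J_0(\rho,B_{\tau R})\le J_0(\tilde\rho,B_{\tau R})+C_\tau R^{n-3/2}\log R .
$$
\end{lem}

\begin{proof}
By \eqref{basic} there is an annulus $A=B_{s+\sqrt R}\setminus B_s$ contained
in $B_{(1+\tau)R/2}\setminus B_{\tau R}$ with
$\int_A|\D\uu|^2\le C_\tau R^{n-3/2}$. Fix $f\in\Sp$ and let
$v=\eta f+(1-\eta)\omega$, where $\eta$ decreases linearly from $1$ to $0$
across $A$. Then
$$
\int_A\rho^2|\D v|^2\le C_\tau R^{n-3/2}.
$$
Take $\delta=1/R$. Define $\tilde\uu$ as $\tilde\rho f$ in $B_s$, as
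$\rho\,\Pi^\delta_y(v)$ in $A$, and as $\uu$ elsewhere. By \eqref{proj} and
the bound $|\D\rho|\le C$, the energy density of $\tilde\uu$ in $A$ is at most
$$
j(\rho)+\frac{C\rho^2|\D v|^2}{\max\{|v-y|,\delta\}^2}
+C\,\one_{\{|v-y|<\delta\}} .
$$
Averaging over $|y|<1/2$, we find $y$ for which
$$
J(\tilde\uu,A)\le J_0(\rho,A)+C\log R\int_A\rho^2|\D v|^2+C\delta^2|A| .
$$
The claim follows from the minimality of $\uu$, since $J(\uu,D)\ge
J_0(\rho,D)$ on every set $D$.
\end{proof}

We now fix the notation for rescalings. If $\uu_k$ is a minimizer in
$B_{R_k}$ and $R_k\to\infty$, then $\rho_k$ and $\omega_k$ denote the modulus
and the direction of $\uu_k(R_kx)$, $x\in B_1$, and
$$
\mu_k=\Big(\frac1{2R_k}|\D\rho_k|^2+R_kF(\rho_k)\Big)dx .
$$
Note that $|\D\Phi(\rho_k)|\,dx\le\mu_k$, and that the $\mu_k$ are locally
bounded by \eqref{basic}.

\begin{prop}\label{prop:min}
Let $m\ge2$. Along a subsequence, $\rho_k\to\one_E$ in $L^1(B_1)$ and a.e.,
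where $E$ is a local minimizer of the perimeter in $B_1$. Moreover
$\mu_k\rightharpoonup\sigma|D\one_E|$.
\end{prop}

\begin{proof}
By Modica's theorem \cite{Mod87}, a subsequence converges to some $\one_E$,
and $\liminf\mu_k(U)\ge\sigma\Per(E,U)$ for open $U\Subset B_1$. Let
$\tilde E$ be a set of finite perimeter with $\tilde E\triangle E\Subset
B_s$, and let $s<t<1$. The same theorem provides $v_k:B_{tR_k}\to[0,1]$ with
$v_k(R_k\cdot)\to\one_{\tilde E}$ in $L^1$ and
$$
R_k^{1-n}J_0(v_k,B_{tR_k})\to\sigma\Per(\tilde E,B_t).
$$

Interpolate linearly between $v_k$ and $|\uu_k|$ in a shell of width one
inside $B_{tR_k}\setminus B_{sR_k}$. Since $\sqrt F$ is Lipschitz, the energy
in the shell is bounded by the integral over it of
$$
C\big(j(v_k)+j(|\uu_k|)+(v_k-|\uu_k|)^2\big).
$$
This function has integral $o(R_k^n)$ over $B_{tR_k}\setminus B_{sR_k}$, so
some shell contributes $o(R_k^{n-1})$. Lemma~\ref{lem:almost} then gives
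$$
\sigma\Per(E,B_s)\le\limsup\mu_k(B_s)\le\sigma\Per(\tilde E,B_t).
$$
Letting $t\downarrow s$, for $s$ outside a countable set, we get the
minimality of $E$. The choice $\tilde E=E$ gives
$\mu_k(B_s)\to\sigma\Per(E,B_s)$. Together with the lower bound on open sets,
this proves the convergence of the measures.
\end{proof}

We measure the flatness of the interface and of the direction by
$$
\alpha(R)=\inf_P\fint_{B_R}|\rho-\one_P|,\qquad
\beta(R,f)=\Big(\fint_{B_R}|\uu-\rho f|^2\Big)^{1/2},
$$
where $P$ ranges over half-spaces. For $n\le7$, entire minimizers of the
perimeter are half-spaces \cite{Giu84}. Applying Proposition~\ref{prop:min}
in arbitrarily large balls, we conclude that
\begin{equation}\label{simons}
\lim_{R\to\infty}\alpha(R)=0\qquad\text{for every minimizer in $\R^n$, $n\le7$.}
\end{equation}

\section{A Sobolev type inequality}\label{sec:sob}

The weight $\rho^2$ is exponentially small in the disordered phase and may
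vanish at defects. In this section we show that Rellich's theorem holds for it
nonetheless. The following estimate uses only Proposition~\ref{prop:sub}(i).
It is a diffuse version of the inequality
$\int_{\p E}\psi\le\int_E|\D\psi|$ for a minimal set $E$; compare
\cite{BG72}.

\begin{thm}\label{thm:trace}
Let $m\ge2$ and let $\uu$ be a minimizer in $\Omega$. If $\psi\ge0$ is
admissible with compact support in $\Omega$, and $0<\lambda\le1/12$, then
\begin{equation}\label{trace}
\int j(\rho)\,\psi^2\le\frac C\lambda\int\rho^2|\D\psi|^2
+C\lambda\int\rho^2\psi^2 .
\end{equation}
\end{thm}

\begin{proof}
For $t>0$ let
$$
\chi_t=\min\Big\{1,\frac{(t-\psi)^+}{\lambda t}\Big\},\qquad
S_t=\{(1-\lambda)t<\psi<t\}.
$$
Thus $\chi_t=0$ on $\{\psi\ge t\}$ and $\chi_t=1$ on
$\{\psi\le(1-\lambda)t\}$. On $S_t$ we have, by \eqref{quad},
$$
j(\chi_t\rho)\le|\D\rho|^2+\frac{\rho^2|\D\psi|^2}{\lambda^2t^2}+C\rho^2 .
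$$
Proposition~\ref{prop:sub}(i) gives
$$
\int_{\{\psi\ge t\}}j(\rho)\le\int_{S_t}\big(j(\chi_t\rho)-j(\rho)\big)
\le\int_{S_t}\Big(j(\rho)+\frac{\rho^2|\D\psi|^2}{\lambda^2t^2}+C\rho^2\Big).
$$
Multiply by $2t$ and integrate over $t>0$. A point lies in $S_t$ exactly when
$\psi<t<\psi/(1-\lambda)$. Over this interval
$$
\int2t\,dt\le6\lambda\psi^2,\qquad\int\frac{2\,dt}{\lambda^2t}\le\frac4\lambda .
$$
Therefore
$$
\int j(\rho)\psi^2\le6\lambda\int j(\rho)\psi^2
+\frac4\lambda\int\rho^2|\D\psi|^2+C\lambda\int\rho^2\psi^2 .
$$
The first term on the right is finite and can be absorbed.
\end{proof}

\begin{cor}\label{cor:cpt}
Let $m\ge2$, and suppose that $\rho_k\to\one_P$ in $L^1(B_1)$ for a half-space
$P$. Let $\psi_k$ be admissible for $\rho_k$, with
$$
\sup_k\int_{B_\tau}\rho_k^2\big(\psi_k^2+|\D\psi_k|^2\big)<\infty
\qquad\text{for all }\tau<1 .
$$
Then there is $\psi$, belonging to $H^1(P\cap B_\tau)$ for all $\tau<1$, such
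that along a subsequence
$$
\rho_k\psi_k\to\one_P\psi\ \text{ strongly},\qquad
\rho_k^2\D\psi_k\rightharpoonup\one_P\D\psi\ \text{ weakly in }L^2_{\loc}(B_1).
$$
\end{cor}

\begin{proof}
We may assume $\rho_k\to\one_P$ a.e. After rescaling, \eqref{trace} with
$\lambda=1/R_k$ reads
$$
\int\psi^2d\mu_k\le C\int\rho_k^2(\psi^2+|\D\psi|^2).
$$
Apply it to $|\psi_k|$ times a cutoff. This gives
\begin{equation}\label{mub}
\int_{B_\tau}(1+\psi_k^2)\,d\mu_k\le C_\tau .
\end{equation}
By \eqref{quad} and \eqref{mub}, both $\Phi(\rho_k)\psi_k$ and
$\Phi(\rho_k)\psi_k^2$ are bounded in $W^{1,1}(B_\tau)$. The second bound and
Sobolev's inequality show that $\rho_k\psi_k$ is bounded in
$L^{2n/(n-1)}(B_\tau)$. By the first, $\Phi(\rho_k)\psi_k$ subconverges in
$L^1_{\loc}$ and a.e.\ to a function that we call $\sigma\psi$.

In $P$ we have $\rho_k\to1$, so $\rho_k\psi_k\to\psi$ a.e. Outside $P$, we use
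that $|\{\rho_k>1/2\}\setminus P|\to0$ and that
$$
\int_{B_\tau\cap\{\rho_k\le1/2\}}\rho_k^2\psi_k^2
\le C\int_{B_\tau}F(\rho_k)\psi_k^2\le\frac{C_\tau}{R_k}.
$$
Hence $\rho_k\psi_k\to\one_P\psi$ in measure, and by the higher integrability
also in $L^2_{\loc}$.

Let $Z$ be a weak limit of $\rho_k\D\psi_k$ in $L^2_{\loc}$. The factors
$\rho_k$ and $\Phi(\rho_k)/\rho_k$ are bounded and converge a.e., so
$$
\rho_k^2\D\psi_k\rightharpoonup\one_PZ,\qquad
\Phi(\rho_k)\D\psi_k\rightharpoonup\sigma\one_PZ .
$$
If $K\subset P\cap B_1$ is compact, then $\mu_k(K)\to0$ by
Proposition~\ref{prop:min}. Thus, by \eqref{mub},
$$
\int_K|\psi_k||\D\Phi(\rho_k)|\le\mu_k(K)^{1/2}
\Big(\int_K\psi_k^2\,d\mu_k\Big)^{1/2}\to0 .
$$
Passing to the limit in the product rule for $\D(\Phi(\rho_k)\psi_k)$, we find
$\D\psi=Z$ in $P\cap B_1$.
\end{proof}

\section{Improvement of Flatness \\ (Proof of Theorem \ref{thm:flat})}
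\label{sec:flat}

Theorem~\ref{thm:flat} will follow by iterating the next lemma.

\begin{lem}[Improvement of Flatness]\label{lem:impf}
Let $m\ge3$. There is a universal $C_0$ such that for each $\theta\in(0,1/8)$
there is $\eps_0>0$ with the following property. Let $\uu$ be a minimizer in
$B_R$, $R\ge1/\eps_0$, and suppose that
$$
\alpha(R)\le\eps_0,\qquad\beta(R,f)\le\eps,\qquad0<\eps\le\eps_0 .
$$
Then there is $\bar f\in\Sp$ with $|\bar f-f|\le C_0\eps$ and
$\beta(\theta R,\bar f)\le C_0\theta\eps$.
\end{lem}

No relation between $\eps$ and $R$ is required. The linearized problem is the
Neumann problem in a half-space $P$:
\begin{equation}\label{lin}
\int_P\D w\cdot\D\varphi=0\qquad\text{for all }\varphi\in C_c^\infty(B_1).
\end{equation}

\begin{lem}\label{lem:lin}
Let $w\in H^1(P\cap B_\tau)$ for all $\tau<1$. If $w$ solves \eqref{lin} and
$\int_{P\cap B_1}w^2\le|B_1|$, then $|w|+|\D w|\le C(n)$ in $P\cap B_{1/8}$.
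\end{lem}

\begin{proof}
If $\p P$ misses $B_{1/4}$, this is the interior estimate for harmonic
functions. Otherwise pick $x_0\in\p P\cap B_{1/4}$. The even reflection of $w$
is harmonic in $B_{1/2}(x_0)$, and $B_{1/8}\subset B_{3/8}(x_0)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:impf}]
We argue by contradiction, in three steps.

\step{Step 1 (Compactness):} Suppose that the conclusion fails for minimizers
$\uu_k$ in $B_{R_k}$, where $R_k\to\infty$, $\alpha(R_k)\to0$ and
$\beta(R_k,f_k)\le\eps_k\to0$. The constant $C_0$ is chosen in Step 3. After
rotating the target, $f_k=f^1$. Along a subsequence, $\rho_k\to\one_P$ for
some half-space $P$. Set
$$
w_k=\frac{\omega_k-f^1}{\eps_k}.
$$
Then $\int_{B_1}\rho_k^2|w_k|^2\le|B_1|$, and \eqref{cacc} bounds
$\rho_k\D w_k$ in $L^2_{\loc}(B_1)$. By Corollary~\ref{cor:cpt},
$$
\rho_kw_k\to\one_Pw,\qquad\rho_k^2\D w_k\rightharpoonup\one_P\D w
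\qquad\text{in }L^2_{\loc}(B_1),
$$
and $\int_{P\cap B_1}|w|^2\le|B_1|$. Since $|\omega_k|=1$, we have
$w_k^1=-\frac12\eps_k|w_k|^2$. Therefore $w^1=0$.

\step{Step 2 (Linearized problem):} Let $2\le i\le m$. By \eqref{sys}, the
field
$$
u^1\D u^i-u^i\D u^1=\rho^2(\omega^1\D\omega^i-\omega^i\D\omega^1)
$$
is divergence free. After rescaling and dividing by $\eps_k$, it becomes
$$
\rho_k^2\D w_k^i+\eps_k\rho_k^2\big(w_k^1\D w_k^i-w_k^i\D w_k^1\big).
$$
The second term is $O(\eps_k)$ in $L^1_{\loc}$. Hence $w^i$ solves
\eqref{lin}.

\step{Step 3 (Improvement of flatness):} By Lemma~\ref{lem:lin} there is
$\xi\perp f^1$ with $|\xi|\le C$ and $|w-\xi|\le C\theta$ in $P\cap B_\theta$.
Put
$$
\bar f_k=\frac{f^1+\eps_k\xi}{|f^1+\eps_k\xi|}=f^1+\eps_k\xi+O(\eps_k^2).
$$
The strong convergence of $\rho_kw_k$ gives
$$
\frac1{\eps_k^2}\fint_{B_\theta}\rho_k^2|\omega_k-\bar f_k|^2\to
\fint_{B_\theta}\one_P|w-\xi|^2\le C\theta^2 .
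$$
For a large universal $C_0$, the conclusion thus holds for large $k$. This is
a contradiction.
\end{proof}

To iterate, we need the interface to stay flat. A qualitative statement is
enough.

\begin{lem}\label{lem:geo}
There are universal $C_1,\delta_0>0$ such that for each $\theta\in(0,1/8)$ and
$\delta\in(0,\delta_0]$ there is $R(\theta,\delta)$ with the following
property. If $\uu$ is a minimizer in $B_R$, $R\ge R(\theta,\delta)$, and
$\alpha(R)\le\delta$, then $\alpha(\theta R)\le C_1\theta\delta$.
\end{lem}

\begin{proof}
If this fails for a sequence $R_k\to\infty$, Proposition~\ref{prop:min} gives
a perimeter minimizer $E$ in $B_1$ with
$|(E\triangle P)\cap B_1|\le\delta|B_1|$ for some half-space $P$. We use the
classical theory of minimal sets \cite{Giu84}, with $\delta_0$ small.

If $\p P$ misses $B_{1/4}$, the density estimates show that $\p E$ misses
$B_{1/8}$. Otherwise, by De Giorgi's theorem, $\p E$ is a minimal graph of
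small slope over $\p P$ in a fixed neighborhood of $\overline{B_{1/8}}$. The
$L^1$ norm of the graph function is at most $C\delta$, and by elliptic
estimates so are its second derivatives in $B_{1/8}$.

In both cases some half-space $P'$ satisfies
$\fint_{B_\theta}|\one_E-\one_{P'}|\le C\theta\delta$. With $C_1=2C$, this
contradicts the choice of the sequence.
\end{proof}

\begin{cor}\label{cor:decay}
Let $m\ge3$. There are universal $\eps_1,R_1>0$ such that the following holds.
Let $\uu$ be a minimizer in $B_R$ with $\alpha(R)\le\eps_1$ and
$\beta(R,f)\le\eps\le\eps_1$. Then for each $r\in[R_1,R]$ there is
$f_r\in\Sp$ with
$$
|f_r-f|\le C\eps,\qquad\beta(r,f_r)\le C(r/R)^{1/2}\eps .
$$
\end{cor}

\begin{proof}
Fix $\theta$ with $C_0\theta\le\theta^{1/2}$ and $C_1\theta\le1/2$. Let
$\eps_1=\min\{\eps_0,\delta_0\}$ and
$R_1=\max\{1/\eps_0,R(\theta,\eps_1)\}$. As long as $\theta^iR\ge R_1$,
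Lemmas~\ref{lem:impf} and~\ref{lem:geo} give inductively $f_0=f,f_1,\dots$
with
$$
\alpha(\theta^iR)\le\eps_1,\qquad\beta(\theta^iR,f_i)\le\theta^{i/2}\eps,
\qquad|f_{i+1}-f_i|\le C_0\theta^{i/2}\eps .
$$
Take $f_r=f_i$, where $\theta^{i+1}R<r\le\theta^iR$.
\end{proof}

We use Savin's theorem in the following form. The flatness of level sets
assumed in \cite{Sav09} follows from our $L^1$ assumption by the density
estimates of \cite{CC95}.

\begin{thm}[\cite{Sav09}]\label{thm:savin}
Let $\rho:\R^n\to[0,1]$ be an entire minimizer of $J_0$ with
$\liminf_{R\to\infty}\alpha(R)=0$. Then $\rho\equiv0$, $\rho\equiv1$, or
$\rho=u_0(\langle x,e\rangle-b)$.
\end{thm}

\begin{prop}\label{prop:liou}
Let $m\ge3$ and let $\uu$ be an entire minimizer. If $\alpha(R_k)\le\eps_1$
and $\beta(R_k,f_k)\le\eps_1$ for some $R_k\to\infty$ and $f_k\in\Sp$, then
$\uu$ is constant or planar.
\end{prop}

\begin{proof}
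Fix $r\ge R_1$ and let $k\to\infty$ in Corollary~\ref{cor:decay}. We get
$\min_f\beta(r,f)=0$. As $r$ is arbitrary, $\uu=\rho f$ in $\R^n$ for a single
$f$. Comparison with maps $\tilde\rho f$ shows that $\rho$ minimizes $J_0$.
For fixed $i$ and large $k$, repeated use of Lemma~\ref{lem:geo} gives
$\alpha(\theta^iR_k)\le2^{-i}\eps_1$. Hence $\liminf\alpha=0$, and
Theorem~\ref{thm:savin} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
If $\uu$ is $\bar\eps$-flat in $B_R$, then $\alpha(R)\le\bar\eps$ and
$\beta(R,f)^2\le4\bar\eps$. So Proposition~\ref{prop:liou} applies when
$\bar\eps$ is small. Constants are not $\bar\eps$-flat if $\bar\eps<1/2$.
\end{proof}

\section{One-dimensional symmetry \\ (Proof of Theorems \ref{thm:main}(a),
\ref{thm:int}(a) and \ref{thm:two})}\label{sec:sym}

We first identify the blow-downs of an entire minimizer.

\begin{prop}\label{prop:bd}
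Let $m\ge3$, $n\le7$, let $\uu$ be an entire minimizer, and let
$R_k\to\infty$. Along a subsequence,
$$
\uu(R_k\cdot)\to\one_P\,\omega_*\quad\text{in }L^2_{\loc}(\R^n),
$$
where $P$ is a half-space and $\omega_*:\R^n\to\Sp$ is a locally minimizing
harmonic map with $\int_{B_r}|\D\omega_*|^2\le Cr^{n-2}$ for large $r$. If
$\p P\ne\emptyset$, then $\omega_*$ is even with respect to $\p P$. If
$\omega_*$ is constant, then $\uu$ is constant or planar.
\end{prop}

\begin{proof}
As in \eqref{simons}, we may assume that $\rho_k\to\one_P$ in $L^1_{\loc}$. If
$P=\emptyset$, we take $\omega_*$ constant. Otherwise, \eqref{cacc} gives
$$
\int_{B_r(x)}\rho_k^2|\D\omega_k|^2\le Cr^{n-2}
$$
for all balls. By Corollary~\ref{cor:cpt} and a diagonal argument,
$\rho_k\omega_k\to\one_P\omega_*$ and
$\rho_k^2\D\omega_k\rightharpoonup\one_P\D\omega_*$, with $|\omega_*|=1$ in
$P$. We extend $\omega_*$ by even reflection. The energy bound passes to the
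limit.

We check minimality, using balls centered at a point of $\p P$ when
$P\neq\R^n$. Let $\nu$ be a weak limit of the measures
$\rho_k^2|\D\omega_k|^2dx$, and let $s$ satisfy $\nu(\p B_s)=0$. Let
$\zeta\in H^1_{\loc}(\R^n;\Sp)$ agree with $\omega_*$ outside $B_s$. The
inequality \eqref{glue} is invariant under scaling, and
$\rho_k(\omega_k-\zeta)\to0$ in $L^2(B_t\setminus B_s)$. Hence
$$
\int_{P\cap B_s}|\D\omega_*|^2\le\int_{P\cap B_s}|\D\zeta|^2
+C\nu(\overline{B_t}\setminus B_s)+C\int_{B_t\setminus B_s}|\D\zeta|^2 .
$$
The last two terms vanish as $t\downarrow s$. If $P\ne\R^n$, we add the same
inequality for the reflection of $\zeta$. In either case $\omega_*$ is
minimizing in $B_s$.

Finally, if $\omega_*\equiv f$, then $\alpha(R_k)+\beta(R_k,f)\to0$, and
Proposition~\ref{prop:liou} applies.
\end{proof}

We recall what is known about \emph{minimizing tangent maps}, that is,
$0$-homogeneous locally minimizing harmonic maps $\R^n\to\Sp$.

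\begin{thm}\label{thm:hm}
Let $m\ge3$.
\begin{enumerate}
\item[(i)] \textup{(\cite{SU84,Oka94,LW06})} If $n\le\min\{m-1,5\}$, or if
$n=6$ and $m\ge11$, then every minimizing tangent map is constant.
\item[(ii)] \textup{(\cite{BCL86})} If $n=m=3$, every nonconstant minimizing
tangent map is of the form $Qx/|x|$ with $Q\in O(3)$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorems \ref{thm:main}(a) and \ref{thm:int}(a)]
Let $P$ and $\omega_*$ be as in Proposition~\ref{prop:bd}. By the energy
bound, the monotonicity formula and the strong compactness of minimizing maps
\cite{Sim96}, the maps $\omega_*(r\,\cdot)$ subconverge in $H^1_{\loc}$ to a
minimizing tangent map $\omega_\infty$ as $r\to\infty$. If $\omega_\infty$ is
constant, monotonicity forces $\omega_*$ to be constant. Together with
Theorem~\ref{thm:hm}(i), this proves Theorem~\ref{thm:main}(a).

Now let $n=m=3$, and suppose that $\uu$ has an interface. We can choose $R_k$
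so that $P\ne\R^3$. Then either $P=\emptyset$, or $\omega_\infty$ is even with
respect to a plane through the origin. No map $Qx/|x|$ has this symmetry. So
$\omega_*$ is constant, and $\uu$ is constant or planar. Constant minimizers
have no interface.
\end{proof}

For $m=2$, Lemma~\ref{lem:glue} is not available. In the absence of zeros, the
phase solves a linear equation, which serves the same purpose.

\begin{proof}[Proof of Theorem \ref{thm:two}]
Write $\uu=\rho(\cos\phi,\sin\phi)$ with $\phi\in C^2(\R^n)$. By \eqref{sys},
\begin{equation}\label{phase}
\dv(\rho^2\D\phi)=0 .
\end{equation}
For a locally Lipschitz $\psi$, set
$$
H_\psi(R)=\min_{c\in\R}\fint_{B_R}\rho^2(\psi-c)^2,\qquad
D_\psi(R)=R^2\fint_{B_R}\rho^2|\D\psi|^2 .
$$
By \eqref{basic}, $D_\phi(R)\le CR$. By \eqref{simons},
Corollary~\ref{cor:cpt} applies along any sequence $R_k\to\infty$, after
passing to a subsequence.

\step{Step 1 (Growth of the phase):} We claim that there is $K$ such that, for
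all $R\ge K$ and all $\psi$,
\begin{equation}\label{poin}
H_\psi(R)\le\tfrac14H_\psi(2R)+KD_\psi(2R).
\end{equation}
Otherwise there are $R_k\to\infty$ and $\psi_k$ with $H_{\psi_k}(R_k)=1$,
$H_{\psi_k}(2R_k)\le4$ and $D_{\psi_k}(2R_k)\to0$. Subtract the optimal
constant for $B_{2R_k}$ and apply Corollary~\ref{cor:cpt} at the scale
$2R_k$. The limit is constant on the convex set $P\cap B_1$. Hence
$H_{\psi_k}(R_k)\to0$, a contradiction.

Apply \eqref{poin} to $\psi=\max\{-L,\min\{\phi,L\}\}$ at the radii $2^iR$.
Since $H_\psi\le L^2$ and $D_\psi\le D_\phi$, iteration gives
$$
H_\psi(R)\le K\sum_{i\ge0}4^{-i}D_\phi(2^{i+1}R)\le CKR .
$$
Letting $L\to\infty$, we get $H_\phi(R)\le CKR$ for $R\ge K$.

\step{Step 2 (Decay):} Suppose that $\phi$ is not constant, so that
$H_\phi(R)>0$ for large $R$. Given $R_k\to\infty$, let $c_k$ be the optimal
constants and put
$$
w_k=\frac{\phi(R_k\cdot)-c_k}{H_\phi(R_k)^{1/2}} .
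$$
The Caccioppoli inequality for \eqref{phase} bounds $\rho_k\D w_k$ in
$L^2_{\loc}(B_1)$. By Corollary~\ref{cor:cpt} and \eqref{phase}, a subsequence
of $\rho_kw_k$ converges in $L^2_{\loc}$ to $\one_Pw$, where $w$ solves
\eqref{lin}. Lemma~\ref{lem:lin} then yields
$$
\limsup_{R\to\infty}\frac{H_\phi(\theta R)}{H_\phi(R)}\le C\theta^2,
\qquad0<\theta<1/8 .
$$
Fix $\theta$ with $C\theta^2<\theta^{3/2}$. For large $r$, Step 1 gives
$$
H_\phi(r)\le\theta^{3i/2}H_\phi(\theta^{-i}r)\le CK\theta^{i/2}r\to0
\quad\text{as }i\to\infty,
$$
a contradiction. Thus $\uu=\rho f$, and $\rho$ minimizes $J_0$. We conclude by
\eqref{simons} and Theorem~\ref{thm:savin}.
\end{proof}

\section{Non-planar minimizers \\ (Proof of Theorems \ref{thm:main}(b) and
\ref{thm:int}(b))}\label{sec:ex}

A minimizer in $\R^n$ remains a minimizer when viewed as a map on $\R^{n+1}$,
as one sees by slicing. The properties of being non-planar and of having an
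interface are preserved. It is therefore enough to treat the lowest dimension
in each statement.

The first construction follows the usual one for Ginzburg--Landau vortices;
compare \cite{MP10}. In dimension seven we need the following result.

\begin{thm}[\cite{INSZ18,INSZ20}]\label{thm:insz}
Let $7\le n\le m$, and let $G\in C^2(\R)$ be strictly convex with
$G(0)=G'(0)=0$. Among maps $\vv:B_R\to\R^m$ equal to $(x/R,0)$ on $\p B_R$,
the energy $\int_{B_R}\frac12|\D\vv|^2+G(1-|\vv|^2)$ has a unique minimizer.
It is of the form $(h(|x|)x/|x|,0)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Let $n=\min\{m,7\}$. For large $R$, let $\uu_R$ minimize $J(\cdot,B_R)$ with
boundary values $(x/R,0)$. By truncation we may take $|\uu_R|\le1$. Then
$\uu_R$ is smooth up to the boundary and $|\D\uu_R|\le C$. Comparison with
$(x/|x|,0)$ gives $J(\uu_R,B_R)\le CR^{n-2}$.

\step{Step 1 (Existence of a core):} Since $F''(1)>0$, there are
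$t_0\in(0,1)$ and $G$ as in Theorem~\ref{thm:insz} with $F(t)=G(1-t^2)$ for
$t\in[t_0,1]$. We claim that $|\uu_R(x_R)|=t_0$ at some $x_R\in B_R$.

Suppose instead that $|\uu_R|>t_0$ everywhere, and write
$\uu_R=(\uu',\uu'')\in\R^n\times\R^{m-n}$. By degree theory $\uu'$ has a zero.
So $n=7<m$ and $\uu''\not\equiv0$. The map $\vv=(\uu',|\uu''|,0,\dots,0)$ has
no more energy than $\uu_R$. It is therefore a minimizer too, and
$$
\Delta\vv=V\vv,\qquad V=-2G'(1-|\vv|^2).
$$
By the strong maximum principle, $|\uu''|$ is a positive solution of this
linear equation. Hence $\int|\D\varphi|^2+V|\varphi|^2\ge0$ on $H^1_0(B_R)$.
By the convexity of $G$, replacing $\vv$ with $\vv+\varphi$ increases the
energy of Theorem~\ref{thm:insz} by at least
$\frac12\int(|\D\varphi|^2+V|\varphi|^2)$. So $\vv$ minimizes that energy.
This contradicts Theorem~\ref{thm:insz}, since $\uu''\not\equiv0$.

\step{Step 2 (Monotonicity):} Write $\uu=\uu_R$, let $\mathfrak e$ be its
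energy density, and put
$$
Y=x-x_R,\qquad\Theta(r)=r^{2-n}\int_{B_r(x_R)\cap B_R}\mathfrak e .
$$
By \eqref{sys},
$$
\dv\big(\mathfrak e\,Y-\langle\p_Y\uu,\D\uu\rangle\big)
=n\mathfrak e-|\D\uu|^2\ge(n-2)\mathfrak e .
$$
On $\p B_R$, with outer normal $N$, we have $F(|\uu|)=0$, the tangential
gradient satisfies $|\D_T\uu|^2=(n-1)R^{-2}$, and
$|Y|^2/(2R)\le\langle Y,N\rangle\le2R$. The normal component of the field
above is therefore at most
$$
\tfrac12\langle Y,N\rangle\big(|\D_T\uu|^2-|\p_N\uu|^2\big)
+|Y||\D_T\uu||\p_N\uu|\le2R|\D_T\uu|^2\le\frac CR .
$$
On $\p B_r(x_R)$ it is at most $r\mathfrak e$. The divergence theorem gives
$\Theta'(r)\ge-C/R$.

Now $\Theta(2R)\le C$, while $\Theta(1)\ge c$ by Step 1 and the gradient
bound. Hence there are universal $c_0,C>0$ with
\begin{equation}\label{theta}
c_0\le\Theta(r)\le C\qquad\text{for }1\le r\le c_0R .
\end{equation}

\step{Step 3 (The core is far from the boundary):} Along a subsequence,
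$\uu_R(R\,\cdot)$ converges weakly in $H^1(B_1)$ to a map $v$. Its modulus
lies in $H^1$, takes only the values $0$ and $1$, and has trace $1$. So
$|v|=1$. For each $\Sp$-valued $\zeta$ with the same trace,
$$
R^{2-n}J(\uu_R,B_R)\le\frac12\int_{B_1}|\D\zeta|^2 .
$$
It follows that $v$ is a minimizing harmonic map. Taking $\zeta=v$, we see
that the rescaled energy densities converge to $\frac12|\D v|^2$ in $L^1$.

Minimizing maps with smooth boundary values are smooth near the boundary
\cite{SU83}. If $x_R/R$ accumulated at $z\in\p B_1$, then \eqref{theta} would
give
$$
c_0\le s^{2-n}\int_{B_s(z)\cap B_1}|\D v|^2=O(s^2)
$$
for small $s$, which is absurd.

Thus $\uu_R(x_R+\cdot)$ subconverges to an entire minimizer $\uu$. It
satisfies $|\uu(0)|=t_0$ and, by \eqref{theta}, $J(\uu,B_r)\le Cr^{n-2}$ for
$r\ge1$. Such a map is neither constant nor planar.
\end{proof}

In the second construction, a line of defects is forced to end on the
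interface. We need a clearing-out lemma for averages, which is insensitive to
defects.

\begin{lem}\label{lem:clear}
There are universal $\delta_1,L>0$ such that the following holds for
$a\in\{0,1\}$. If $\uu$ is a minimizer in $B_r$, $r\ge L$, and
$\fint_{B_r}|\rho-a|\le\delta_1$, then $\fint_{B_L}|\rho-a|<1/2$.
\end{lem}

\begin{proof}
Choose $\delta_1<2^{-n-1}$ so small that any perimeter minimizer $E$ in $B_1$
with $\fint_{B_1}|\one_E-a|\le\delta_1$ has $\one_E=a$ in $B_{1/2}$. This is
possible by the density estimates \cite{Giu84}. By
Proposition~\ref{prop:min}, there is $L$ such that for $r\ge L$ the bound
$\fint_{B_r}|\rho-a|\le\delta_1$ implies the same bound in $B_{r/2}$. Halve
the radius until it lies in $[L,2L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:int}(b)]
Let $n=m+1$, $P=\{x_n>0\}$ and $\zz(x)=x'/|x'|$. Since $m\ge3$, we have
$\zz\in H^1_{\loc}(\R^n;\Sp)$. Let $\uu_R$, with $|\uu_R|\le1$, minimize
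$J(\cdot,B_R)$ among maps equal to $u_0(x_n)\zz$ outside $B_R$.

\step{Step 1 (Blow-down):} We claim that
\begin{equation}\label{limit}
\uu_R(R\,\cdot)\to\one_P\,\zz\quad\text{in }L^1(B_1).
\end{equation}
Let $\rho$ and $\omega$ be the modulus and the direction of $\uu_R$. Writing
$\D'$ for the gradient in $x'$, we have
$j(\rho)-\p_n\Phi(\rho)\ge\frac12|\D'\rho|^2$. Also
$\int_{B_R}\p_n\Phi(\rho)=J_0(u_0(x_n),B_R)$. Comparison with $u_0(x_n)\zz$
therefore gives
\begin{equation}\label{cal}
\int_{B_R}\big(j(\rho)-\p_n\Phi(\rho)\big)+\frac12\int_{B_R}\rho^2|\D\omega|^2
\le\frac12\int_{B_R}u_0(x_n)^2|\D\zz|^2\le CR^{n-2}.
\end{equation}
By Cauchy--Schwarz, $\int_{B_R}|\D'\Phi(\rho)|\le CR^{n-3/2}$. Integrating
along lines parallel to the $x_1$ axis, we deduce that
$\rho(R\,\cdot)\to\one_P$ in $L^1_{\loc}(\R^n)$. By \eqref{cal}, the rescaled
measures $j(\rho)\,dx$ then converge to $\sigma\p_n\one_P$. In particular they
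tend to zero on compact subsets of $P$.

Now use
$\D(\Phi(\rho)\omega)=\omega\otimes\D\Phi(\rho)+\Phi(\rho)\D\omega$. After
rescaling, the first term tends to zero in $L^1_{\loc}(P)$ and the second is
bounded in $L^2_{\loc}$. So $\uu_R(R\,\cdot)$ subconverges in $P$ to some
$\omega_*\in H^1_{\loc}(P;\Sp)$, equal to $\zz$ outside $B_1$. By \eqref{cal},
$$
\int_{P\cap B_1}|\D\omega_*|^2\le\int_{P\cap B_1}|\D\zz|^2 .
$$
The map $x'/|x'|$ is minimizing in $\R^m$ \cite{BCL86,Lin87}. Applying this on
each horizontal slice, we find $\p_n\omega_*=0$. Hence $\omega_*=\zz$, which
proves \eqref{limit}.

\step{Step 2 (Behavior on a cylinder):} Let
$$
Q_R=\{|x'|\le R/2,\ |x_n|\le R/2\},\qquad
\bar\rho(x)=\fint_{B_L(x)}|\uu_R| .
$$
For large $R$, \eqref{limit} and Lemma~\ref{lem:clear} with $r=R/8$ show that
$\bar\rho>1/2$ on the top of $Q_R$ and $\bar\rho<1/2$ on its bottom. We claim
that, for large $R$,
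\begin{equation}\label{side}
\langle\uu_R(x),x'\rangle>0\qquad\text{if }x\in Q_R,\ |x'|=R/2,\
\bar\rho(x)=1/2 .
\end{equation}

Suppose that \eqref{side} fails at points $y_R$, along a sequence. We may
assume that $y_R/R\to\bar y$ and that $\uu_R(y_R+\cdot)$ converges to an
entire minimizer $\vv$. Put $f=\zz(\bar y)$ and fix a small $s>0$. By
\eqref{limit}, the map $\uu_R(y_R+\cdot)$ satisfies $\alpha(sR)\to0$, and
$\beta(sR,f)\le Cs$ for large $R$. Corollary~\ref{cor:decay} gives
$\beta(r,f)\le Cs$ for $R_1\le r\le sR$.

Let $R\to\infty$ and then $s\to0$. We obtain $\vv=|\vv|f$. Since
$\fint_{B_L}|\vv|=1/2$, the strong maximum principle gives
$\langle\vv(0),f\rangle>0$. This contradicts the choice of $y_R$.

\step{Step 3 (A zero on the interface):} Consider the continuous map
$(\uu_R,\bar\rho-\frac12):Q_R\to\R^{m+1}$. Deform it linearly to
$(x',\bar\rho-\frac12)$ and then to $(x',x_n)$. By Step 2, no zero appears on
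$\p Q_R$ during either homotopy. The map thus has degree one, and there is
$x_R\in Q_R$ with $\uu_R(x_R)=0$ and $\bar\rho(x_R)=1/2$.

A subsequence of $\uu_R(x_R+\cdot)$ converges to an entire minimizer $\uu$
with
$$
\uu(0)=0,\qquad\fint_{B_L}|\uu|=\frac12 .
$$
By Lemma~\ref{lem:clear}, $\fint_{B_r}(1-|\uu|)>\delta_1$ for all $r\ge L$, so
$\uu$ has an interface. It is not planar, because planar minimizers have no
zeros.
\end{proof}

\end{document}
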